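# Resurgence of WKB expansions of arbitrary order and the limiting zero distribution of eigenpolynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transport matrices and formal WKB solutions of a meromorphic linear differential equation with a large parameter are resurgent, in the sense of endless analytic continuation. The order, the turning points and the poles are arbitrary. We deduce that the zeros of the eigenpolynomials of every nonresonant exactly solvable pencil have a limiting distribution along each of finitely many arithmetic progressions, outside a set of degrees of density zero. Both qualifications are necessary. In particular, the convergence conjecture of Borcea, Bøgvad and Shapiro is false as stated and true in this corrected form.

## 1. Introduction

### 1.1. Earlier work

Shapiro and Solynin [SS] consider Jacobi polynomials whose complex parameters grow linearly with the degree. They show that *if* the root-counting measures converge, the limit lives on trajectories of a quadratic differential. Their Conjecture 2, for exactly solvable operators of any order, also takes convergence as a hypothesis.

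Convergence is known for a fixed nondegenerate operator [BR] and for various Jacobi families, for example [KM]. For pencils of arbitrary order, Borcea, Bøgvad and Shapiro obtained subsequential limits and conjectured convergence [BBS, Conjecture 1].

Locally an eigenpolynomial is a combination of WKB solutions, and the sizes of the coefficients depend on exponentially small terms. Controlling such terms is the resurgence problem, posed for Schrödinger equations by Voros [V] and Écalle [E]. The strongest results I know are these.

- **Order two.** After work including [GT], Nikolaev [Ni] proved resurgence, together with Borel summability, for Schrödinger equations whose quadratic differential has simple zeros.
- **Higher rank.** Simpson [Si1, Si2] continued the Laplace transform of the transport matrices of $\nabla+\lambda\theta$ on a compact curve. Here there are no poles, and $\theta$ is diagonal or generic.
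- **Higher order with poles.** Nemes [Ne] proved Borel summability on domains satisfying geometric conditions. A general construction proposed by Sternin and Shatalov has been only partly justified; see [G].

We prove endless continuation in every order, with poles and without genericity assumptions.

### 1.2. Resurgence

Let $\alpha_1,\dots,\alpha_k$ be distinct meromorphic 1-forms on a compact connected Riemann surface $\bar X$. Let $Z\ne\emptyset$ be a finite set containing their poles and the zeros of their differences, and put $X=\bar X\setminus Z$. Let $J_1,\dots,J_k$ be complementary projections of a finite-dimensional vector space. Consider
$$dY=\Big(\lambda\sum_i\alpha_iJ_i+B(x,1/\lambda)\Big)Y,\tag{1}$$
where the matrix of 1-forms $B(x,h)$ is holomorphic near $X\times\{0\}$. Nothing is assumed about $B$ at $Z$.

This includes every scalar equation
$$\sum_{j=0}^kQ_j(z,h)\,h^j\,y^{(j)}(z)=0,\qquad h=1/\lambda,\tag{2}$$
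in which the $Q_j$ are polynomials in $z$ with coefficients holomorphic at $h=0$, provided $P(z,\xi)=\sum Q_j(z,0)\xi^j$ has $k$ distinct roots $\xi_i(z)$ for generic $z$. Indeed, let $\bar X$ be the curve of the splitting field of $P$, and let $\alpha_i=\xi_i\,dz$. The Vandermonde matrix of the $\xi_i$ transforms the system for $(y,hy',\dots,h^{k-1}y^{(k-1)})$ into (1). We take $Z$ to be the preimage of $Z_0\cup\{\infty\}$, where $Z_0$ consists of the zeros of $Q_k(z,0)$ and of the discriminant of $P$.

**Periods.** Choose small punctured coordinate discs $U_a$ about the points $a\in Z$. Write $i\sim_aj$ if $\alpha_i-\alpha_j$ is holomorphic at $a$.

A *labelled path* is a Lipschitz path $z:[0,1]\to X$ together with a step function $\ell:[0,1]\to\{1,\dots,k\}$. For a $k$-tuple $\beta$ of 1-forms put
$$S_\beta(z,\ell)=\int_0^1\beta_{\ell(u)}(z'(u))\,du,\qquad S=S_\alpha .$$
The path is *admissible* if each jump $i\to j$ of the label occurs at a point $x$ of some $U_a$ with $i\sim_aj$. Its *period* is then
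$$S(z,\ell)-\sum_{\text{jumps}}\int_a^x(\alpha_i-\alpha_j).$$
The period does not change if we slide a jump inside $U_a$, by going out along an arc with label $i$ and returning with label $j$.

Let $\Pi(x_0,x_1)$ be the set of periods of admissible paths from $x_0$ to $x_1$. Let $\Gamma$ be the group generated by the periods of closed admissible paths whose first and last labels agree. By Lemma 1, $\Pi(x_0,x_1)$ is countable and $\Gamma$ is finitely generated.

For $f$ of exponential growth put $\hat f(s)=\int_R^\infty f(\lambda)e^{-\lambda s}d\lambda$. Changing the large number $R$ adds an entire function. We call $\hat f$ *endlessly continuable with singularities in* a countable set $\Pi$ if, for each $T$, there is a finite $\Omega_T\subset\Pi$ such that $\hat f$ continues analytically along every Lipschitz path of length at most $T$ that starts at $s_0$ and avoids $\Omega_T$. Here $s_0\notin\Pi$ has large real part, and its choice is immaterial.

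**Theorem A.** *Let $M(\lambda)$ be the transport matrix of (1) along a path in $X$ from $x_0$ to $x_1$, and let $\varphi$ be holomorphic at $0$. Then the Laplace transform of $\varphi(1/\lambda)M(\lambda)$ is endlessly continuable with singularities in $\Pi(x_0,x_1)$.*

A series $\Psi=\sum a_mh^m$ is *resurgent* if its Borel transform $\mathcal B\Psi=\sum_{m\ge1}a_m\sigma^{m-1}/(m-1)!$ converges near $0$ and is endlessly continuable. In this case the paths start at $0$ and avoid the finite sets afterwards.

**Theorem B.** *The formal WKB solutions of (2) are resurgent. Precisely, let $\psi_j$ be the formal solution with phase $\lambda\int\xi_jdz$, continued along any path from $z_0$ to $z_1$ in $\mathbb C\setminus Z_0$. Then*
$$e^{-\lambda\int_{z_0}^{z_1}\xi_jdz}\,\psi_j(z_1)/\psi_j(z_0)\in\mathbb C[[h]]$$
*is resurgent. This includes the Voros symbols of closed cycles on the spectral curve.*

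### 1.3. Zeros of eigenpolynomials

Call (2), with $k\ge2$, a *nonresonant exactly solvable pencil* if:

- $\deg_zQ_j\le j$ for all $j$;
- the polynomial $\chi(t)=\sum q_jt^j$, where $q_j$ is the coefficient of $z^j$ in $Q_j(z,0)$, has $k$ distinct roots $t_1=1,t_2,\dots,t_k$, none in $[0,1)$;
- for $h=1/n$ and all large $n$ there is a monic polynomial solution $p_n$ of degree $n$.

Every eigenpolynomial family of every pencil of general type in [BBS] has this form, because its eigenvalue divided by $n$ is holomorphic in $1/n$. So do the Jacobi polynomials $P_n^{(An+a,Bn+b)}$ with $A+B\notin[-2,-1]$. So do the polynomials
$${}_kF_{k-1}(-n,A_2n+a_2,\dots,A_kn+a_k;\,B_2n+b_2,\dots,B_kn+b_k;\,z)$$
with complex parameters and distinct $A_j\notin[-1,0]$.

Near infinity the roots $\xi_j=t_j/z+O(z^{-2})$ are single-valued, so $2\pi it_j\in\Gamma$. Define the positive integer $q$ by
$$\Gamma\cap2\pi i\mathbb Q=(2\pi i/q)\mathbb Z .$$

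**Theorem C.** *For every nonresonant exactly solvable pencil there are compactly supported probability measures $\mu_0,\dots,\mu_{q-1}$ and a set $\mathcal E\subset\mathbb N$ of density zero with the following properties.*

*(a) As $n\to\infty$ with $n\equiv r \pmod q$ and $n\notin\mathcal E$, the root-counting measures of $p_n$ converge weakly to $\mu_r$. The zeros stay bounded and accumulate only on $\operatorname{supp}\mu_r\cup Z_0$.*

*(b) Near each point of $\mathbb C\setminus Z_0$, the potential $u_r(z)=\int\log|z-\zeta|\,d\mu_r(\zeta)$ has the form*
$$u_r=\max_j\Big(\operatorname{Re}\int^z\xi_j\,dz+c_j\Big),\qquad c_j\in[-\infty,\infty).$$
*Thus the Cauchy transform of $\mu_r$ solves $P(z,\xi)=0$ almost everywhere. Off $Z_0$, the support is a locally finite union of trajectories of the differentials $-(\xi_i-\xi_j)^2dz^2$.*

*(c) For almost all $x,x'\in X$, lying over $z,z'$, we have $u_r(z)-u_r(z')\in\operatorname{Re}\big(\Pi(x',x)+\Gamma\big)$.*

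Section 7 shows that neither $q$ nor $\mathcal E$ can be dropped.

We do not prove growth bounds in the Borel plane, so we do not claim Borel summability; compare the multisummable examples in [T]. We also do not decide which periods are actually singular, or whether $\mathcal E$ can be taken empty for generic pencils.

**Method.** Following Simpson, we expand $M$ in iterated integrals and deform the simplices of integration. Lipschitz isotopies of simplices are also used by Sauzin [Sa]. The new ingredient is one explicit flow on labelled paths, with estimates independent of the number of jumps. It avoids any analysis of Stokes graphs or local models at turning points.

## 2. Three lemmas on labelled paths

Fix $x_0,x_1$. Shrink the $U_a$ so that their closures are disjoint and miss these points. Give $X$ a conformal metric equal to $|d\zeta|/|\zeta|$ in the coordinate $\zeta$ of each $U_a$. This metric is complete.

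Put $w_{ij}=|\alpha_i-\alpha_j|$. For $i\ne j$ let $e_{ij}$ be the unit vector field with $(\alpha_i-\alpha_j)(e_{ij})=w_{ij}$, and let $e_{ii}=0$. Call a tuple $\beta$ of smooth closed 1-forms *controlled* if
$$|\beta_i-\beta_j|+|\nabla(\beta_i-\beta_j)|\le Cw_{ij}\quad\text{on }X\text{ for all }i,j.$$

For $i\neq j$, on $U_a$ we have $\alpha_i-\alpha_j=\zeta^mg(\zeta)\,d\zeta/\zeta$ with $g$ holomorphic and zero-free on the closed disc. Moreover $m\ge1$ exactly when $i\sim_aj$. This gives two facts, for $i\ne j$.

**(F1)** The tuple $\alpha$ is controlled. Hence $\log w_{ij}$ is Lipschitz and $\nabla e_{ij}$ is bounded.

**(F2)** There is $c>0$ such that $w_{ij}(x)\le c$ implies that $x\in U_a$ for some $a$ with $i\sim_aj$, and that $|\int_a^x(\alpha_i-\alpha_j)|\le Cw_{ij}(x)$.

**Lemma 1.** *There are controlled tuples $\beta^1,\dots,\beta^m$ and complex numbers $\omega_1,\dots,\omega_m$ such that, for every admissible path from $x_0$ to $x_1$, all $S_{\beta^l}$ are integers and the period equals $\sum_l\omega_lS_{\beta^l}$.*

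*Proof.* Choose smooth functions $\phi_i$ that vanish at $x_0,x_1$ and equal $\int_a^x(\alpha_i-\alpha_{i^*})$ on $U_a$, where $i^*$ is the least index with $i^*\sim_ai$. Put $\tilde\alpha_i=\alpha_i-d\phi_i$. Then $\tilde\alpha_i=\tilde\alpha_j$ on $U_a$ whenever $i\sim_aj$, and the period of an admissible path is $S_{\tilde\alpha}$.

Choose $b_a\in U_a$ and let $A=\{x_0,x_1\}\cup\{b_a:a\in Z\}$. Let $W\subset H^1(X,A;\mathbb C)^k$ consist of the tuples whose $i$th and $j$th members agree on the small loop about $a$ whenever $i\sim_aj$. This finite-dimensional space is defined over $\mathbb Q$, so it has a basis of integral classes. It contains the class of $\tilde\alpha$. Let $\omega_l$ be the coordinates of that class.

Represent the basis by tuples $\beta^l$ of closed forms that are constant multiples of $d\arg\zeta$ on each $U_a$. To do so, first adjust a de Rham representative by exact forms near the punctures. Then correct its relative class by the differential of a function that is constant on each $U_a$.

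If $i\sim_aj$, then $\beta_i^l=\beta_j^l$ on $U_a$. Elsewhere $w_{ij}$ is bounded below for $i\ne j$. So $\beta^l$ is controlled.

Sliding each jump of an admissible path to the corresponding $b_a$ changes neither $S_{\tilde\alpha}$ nor any $S_{\beta^l}$. The path then defines an element of $H_1(X,A;\mathbb Z)^k$, and both assertions follow. ∎

Let $N\ge1$ and $\mathcal D=\{(t,t'):0\le t<t'\le1,\ t'-t<1/N\}$. For a labelled path define an energy $E$ and a vector field $V$ along the path by
$$E=N^2\iint_{\mathcal D}w_{\ell(t)\ell(t')}(z(t))\,dt\,dt',\qquad 
V(u)=N^2\iint_{\mathcal D,\ t<u<t'}e_{\ell(t)\ell(t')}(z(u))\,dt\,dt'.$$
Note that $V(0)=V(1)=0$ and $|V|\le1$.

Suppose the label jumps from $i_{l-1}$ to $i_l$ at $u_l$. For closed forms and $\kappa\in\mathbb C$, the variation of $S_\beta$ along $\kappa V$ is
$$dS_\beta(\kappa V)=\sum_l(\beta_{i_{l-1}}-\beta_{i_l})(\kappa V(u_l)).\tag{3}$$
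Put $D=dS(V)$. Since the $\alpha_i$ are complex linear, $dS(\kappa V)=\kappa D$.

In the next two lemmas the constants are independent of $N$, $z$ and $\ell$.

**Lemma 2.** *There are $\varepsilon\in(0,1)$ and $C_1$ such that, if $|z'|\le\varepsilon N$, then*
$$|D|\ge E/2,\qquad |dS_{\beta^l}(\kappa V)|\le C_1|\kappa|E\quad\text{for all }l.$$

*Proof.* Let $\beta$ be controlled. Fix $(t,t')\in\mathcal D$, with labels $i=\ell(t)$ and $j=\ell(t')$. Define functions $f_p=(\beta_i-\beta_p)(\kappa e_{ij})$ on $X$. Then $f_i=0$ and $|f_p|+|df_p|\le C|\kappa|w_{ip}$.

The contribution of $(t,t')$ to (3) is the sum of the jumps of $u\mapsto f_{\ell(u)}(z(u))$ on $(t,t')$. This sum equals
$$f_j(z(t'))-\int_t^{t'}df_{\ell(u)}(z'(u))\,du.\tag{4}$$
On a parameter interval of length $1/N$, each weight $w_{ip}(z(u))$ changes by a factor $1+O(\varepsilon)$, by (F1). The integral in (4) is therefore at most
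$$C|\kappa|\varepsilon N\int_{\{u:(t,u)\in\mathcal D\}}w_{\ell(t)\ell(u)}(z(t))\,du .$$
Integrating this bound against $N^2dt\,dt'$ gives at most $C|\kappa|\varepsilon E$.

The first term of (4) contributes $O(|\kappa|E)$. When $\beta=\alpha$ and $\kappa=1$, that term equals $w_{ij}(z(t'))$ and contributes $(1+O(\varepsilon))E$. Now fix $\varepsilon$ small. ∎

**Lemma 3.** *There are $c_0,C_2>0$ such that, if $|z'|\le\varepsilon N$ and $E\le c_0$, then $z$ has an admissible labelling $\ell^*$, with period $\omega$, satisfying*
$$|S(z,\ell)-\omega|\le C_2E,\qquad |S_{\beta^l}(z,\ell)-S_{\beta^l}(z,\ell^*)|\le1\quad\text{for all }l.$$

*Proof.* Divide $[0,1]$ into $L=\lceil2N\rceil$ equal intervals $I_p$. Choose $t_p\in I_p$ independently and uniformly. Points of the same or adjacent intervals are within $1/N$ of each other. So, by (F1), the expectation of
$$\sum_{p\le L}N\int_{I_p}w_{\ell(t_p)\ell(u)}(z(u))\,du+\sum_{p<L}w_{\ell(t_p)\ell(t_{p+1})}(z(p/L))$$
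is at most $CE$. Fix a choice for which this quantity is at most $CE$, and put $\ell^*=\ell(t_p)$ on $I_p$.

The first sum shows that replacing $\ell$ by $\ell^*$ changes $S_\beta$ by $O(E)$ for each controlled $\beta$. For small $c_0$, the second sum and (F2) show that $\ell^*$ is admissible and that $|S(z,\ell^*)-\omega|=O(E)$. ∎

## 3. Proof of Theorem A

Let $\gamma$ be the given path, which we may take smooth. Choose $R_0$ that bounds $|S(\gamma,\ell)|$ and all $|S_{\beta^l}(\gamma,\ell)|$, for every labelling $\ell$. Put $K=\{|s|\le R_0\}$ and define the finite set
$$\Omega_T=\Pi(x_0,x_1)\cap\Big\{\sum n_l\omega_l:\ n_l\in\mathbb Z,\ |n_l|\le R_0+2C_1T+1\Big\}.$$
Let $M(\lambda,h)$ be the transport matrix when $1/\lambda$ in (1) is replaced by an independent parameter $h$.

**Proposition 4.** *Let $v(\tau,s)$, $0\le\tau\le T$, be a vector field on $\mathbb C$ that is measurable in $\tau$ and uniformly Lipschitz in $s$. Suppose that $|v|\le1$ and that $v=0$ within some distance $\delta>0$ of $\Omega_T$. Let $\Phi_\tau$ be its flow. Then, for some $r>0$,*
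$$M(\lambda,h)=\int e^{\lambda s}\,d\nu_{\tau,h}(s)\qquad(\lambda\in\mathbb C,\ |h|\le r,\ 0\le\tau\le T),$$
*where the matrix measures $\nu_{\tau,h}$ are supported in $\Phi_\tau(K)$, are holomorphic in $h$, and have uniformly bounded total variation.*

*Proof.* We work on the universal cover $\tilde X$.

**Step 1: the flow.** Put $d=\frac12\min(c_0,\delta/C_2)$ and $N(\tau)=N_0e^{a\tau}$. Choose $N_0\ge1$ with $|\gamma'|\le\varepsilon N_0/2$. The constant $a$ is chosen below. For each fixed labelling, solve
$$\partial_\tau z(u)=\kappa V(u),\qquad \kappa=v(\tau,S)\,\frac{\bar D}{\max(|D|,d)^2},\qquad z|_{\tau=0}=\gamma,\tag{5}$$
where $V$ and $D$ are computed with $N=N(\tau)$. Always $|\kappa|\le1/d$ and $|\kappa D|\le1$.

Write $V(u)=\sum c_{ij}(u)e_{ij}(z(u))$. The coefficients $c_{ij}$ depend only on $\ell$ and $N$. If $1_i$ denotes the indicator of $\{\ell=i\}$, extended by zero, then $c_{ij}(0)=0$ and
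$$c_{ij}'(u)=N^2\Big(1_i(u)\int_u^{u+1/N}1_j-1_j(u)\int_{u-1/N}^u1_i\Big).\tag{6}$$
In particular $\sum|c'_{ij}|\le2N$.

The quantities $S$ and $D$ are smooth functions of the finitely many jump points $z(u_l)\in\tilde X$. For these points, (5) is a locally Lipschitz ordinary differential equation with bounded speed in a complete metric. It has a solution on $[0,T]$. This determines $\kappa(\tau)$, and then $z(u,\tau)$ for all $u$.

The distance $\rho$ between $z(u,\tau)$ and $z(\tilde u,\tau)$ satisfies $\dot\rho\le d^{-1}(2N|u-\tilde u|+C\rho)$. For $ad>C$, Gronwall's inequality gives
$$|z'|\le\Big(\frac\varepsilon2+\frac2{ad-C}\Big)N(\tau).$$
Choose $a$ so that the right side is at most $\varepsilon N(\tau)$. Lemmas 2 and 3 then apply at all times.

**Step 2: the action follows $v$.** Lemma 2 gives $|\kappa|E\le2$, so $|S_{\beta^l}|\le R_0+2C_1T$ throughout the flow. If $E\le c_0$, Lemmas 1 and 3 now give $\operatorname{dist}(S,\Omega_T)\le C_2E$.

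Hence $v(\tau,S)\ne0$ forces $E\ge2d$, and so $|D|\ge d$. In all cases, therefore, $\partial_\tau S=\kappa D=v(\tau,S)$. Thus
$$S(z(\cdot,\tau),\ell)\in\Phi_\tau(K).\tag{7}$$

**Step 3: dependence on the labelling.** From now on constants may depend on $T$ and $v$, but not on the labelling. Identify $\tilde X$ with the disc or the plane and write $\alpha_i=\xi_i\,dz$. All the paths stay in one compact disc in $\tilde X$, and $z'$ and $V'$ are uniformly bounded.

Let $\ell$ and $\tilde\ell$ differ on a set of measure $\eta$. Put $\Delta(\tau)=\|z'-\tilde z'\|_{L^1}$, which also bounds $\|z-\tilde z\|_\infty$. By (6), $\|c'_{ij}-\tilde c'_{ij}\|_{L^1}\le C\eta$. Hence
$$\|V-\tilde V\|_\infty\le\|V'-\tilde V'\|_{L^1}\le C(\Delta+\eta).$$
Next, (3) can be rewritten so that
$$S=\int_0^1\xi_\ell(z)z'\,du,\qquad D=\int_0^1\big(\xi_\ell(z)V'+\xi_\ell'(z)z'V\big)\,du .$$
So $|S-\tilde S|$, $|D-\tilde D|$ and $|\kappa-\tilde\kappa|$ are all at most $C(\Delta+\eta)$. Equation (5) gives $\Delta(\tau)\le C\int_0^\tau(\Delta+\eta)$, and therefore
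$$\|z-\tilde z\|_\infty\le C\eta.\tag{8}$$

**Step 4: deforming the series.** Write $B=B(y,h)\,dy$. Iterated variation of constants gives
$$M(\lambda,h)=\sum_{n\ge0}\sum_{i_0,\dots,i_n}\int e^{\lambda S}J_{i_n}B(y_n,h)J_{i_{n-1}}\cdots B(y_1,h)J_{i_0}\,dy_1\wedge\dots\wedge dy_n.\tag{9}$$
Here $S=\sum_{l=0}^n\int_{y_l}^{y_{l+1}}\alpha_{i_l}$, and $y_0,y_{n+1}$ are the endpoints of $\gamma$. The chain of integration is $y_l=\gamma(u_l)$, where $0\le u_1\le\dots\le u_n\le1$.

A point $\mathbf u$ of this simplex defines the labelling equal to $i_l$ on $(u_l,u_{l+1})$, with $u_0=0$ and $u_{n+1}=1$. Run (5) for this labelling and set $y_l(\mathbf u,\tau)=z(u_l,\tau)$. By (8),
$$|y_l(\mathbf u,\tau)-y_l(\tilde{\mathbf u},\tau)|\le C\sum_p|u_p-\tilde u_p|,$$
with $C$ independent of $n$. So every entry of the Jacobian matrix is bounded by $C$. Hadamard's inequality gives
$$|\det(\partial y_l/\partial u_p)|\le C^nn^{n/2}.$$

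During this Lipschitz homotopy, each face of the simplex stays in a complex hyperplane $y_l=y_{l+1}$, $0\le l\le n$. The integrand of (9) is a holomorphic form of top degree, so it is closed and restricts to zero on these hyperplanes. By Stokes' theorem, each integral in (9) is independent of $\tau$.

Choose $r$ so that $B$ is holomorphic and bounded on the compact disc for $|h|\le r$. Remove the factor $e^{\lambda S}$ from each deformed integral and push the remaining measure forward by $S$. By (7), the resulting measures are supported in $\Phi_\tau(K)$. Their total variations sum to at most
$$\sum_n C^{n+1}k^{n+1}\frac{n^{n/2}}{n!}<\infty.\qquad∎$$

**Proof of Theorem A.** Let $s(\tau)$, $0\le\tau\le T$, be a path of speed at most $1$ that avoids $\Omega_T$ and starts at $s_0$, where $\operatorname{Re}s_0>R_0$. Let $2\delta$ be its distance from $\Omega_T$. Apply Proposition 4 to
$$v(\tau,\sigma)=\dot s(\tau)\max\big(0,\,1-|\sigma-s(\tau)|/\delta\big).$$
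Then $s(\tau)=\Phi_\tau(s_0)$, so the distance from $s(\tau)$ to $\Phi_\tau(K)$ is bounded below.

Expand $\varphi(h)M(\lambda,h)=\sum h^mM_m(\lambda)$. After decreasing $r$, we have $M_m=\int e^{\lambda\sigma}d\nu_{\tau,m}$ with $\|\nu_{\tau,m}\|\le Cr^{-m}$. The function
$$\int\frac{d\nu_{\tau,m}(\sigma)}{s-\sigma}$$
is holomorphic on the connected complement of the closed Jordan domain $\Phi_\tau(K)$. For large $\operatorname{Re}s$ it equals $\int_0^\infty M_me^{-\lambda s}d\lambda$, whatever $\tau$ is. An arc from $s(\tau)$ to $\infty$ that avoids $\Phi_\tau(K)$ also avoids $\Phi_{\tau'}(K)$ for $\tau'$ near $\tau$. These functions therefore give the analytic continuation along $s(\tau)$. They are bounded by $Cr^{-m}$ on discs of a fixed radius about $s(\tau)$.

Take $R\ge2/r$ and put $F_m(s)=\int_R^\infty\lambda^{-m}M_me^{-\lambda s}d\lambda$. By the preceding paragraph, $F_m^{(m)}$ continues along the path with bound $Cr^{-m}$. Also $|F_m^{(l)}(s_0)|\le Cr^{-m}R^{l-m}$ for $l<m$. Taylor's formula along the path continues $F_m$, with the bound
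$$C(rR)^{-m}+C^{m+1}/m!$$
on these discs. So $\sum F_m$ converges there, and it continues the required Laplace transform. ∎

## 4. Proof of Theorem B

Now the $J_j$ are the coordinate projections of $\mathbb C^k$. Put $S_j(x)=\int_{x_0}^x\alpha_j$. System (1) has a formal fundamental solution $G(x,h)e^{\lambda\operatorname{diag}(S_j)}$, where $G=\sum G_mh^m$ and $G_0$ is diagonal and invertible. The formal transport on sheet $j$ is
$$\Psi_j=G(x,h)J_jG(x_0,h)^{-1}.$$
It is independent of the normalization of $G$ and is multiplicative under concatenation of paths.

We recall the standard local theory; see, for example, [CRSS]. The $j$th column $g$ of $G$ is computed from
$$(\xi_i-\xi_j)g^i_{m+1}=(g_m^i)'-(Bg)^i_m\quad(i\ne j),\qquad (g^j_m)'=(Bg)^j_m,\qquad g^j(x_0)=1.$$
Each step costs one derivative. Cauchy estimates on shrinking discs give $|G_m|\le C^{m+1}m!$ near $x_0$.

For small $c>0$, the truncation $G^*=\sum_{m\le c\lambda}G_m\lambda^{-m}$ therefore solves the equation for $G$ up to an exponentially small error. By variation of constants, there are a small $b>0$ and a disc about $x_0$ on which $|S_j|<b/8$ and, as $\lambda\to+\infty$,
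$$M(\lambda)=\sum_je^{\lambda S_j(x)}G^*(x)J_jG^*(x_0)^{-1}+O(e^{-b\lambda/2}).\tag{10}$$

The $j$th amplitude has the Gevrey-1 expansion $\Psi_j$. For small $b$ it can thus be replaced in (10) by $\Psi_j|_{h=0}+\int_0^be^{-\lambda\sigma}\mathcal B\Psi_j(\sigma)\,d\sigma$. Taking Laplace transforms, we obtain on $|s|<b/4$
$$\hat M(s)=\sum_j\Big(\frac{\Psi_j|_{h=0}}{s-S_j}-\mathcal B\Psi_j(S_j-s)\log(s-S_j)\Big)+\text{a holomorphic function}.$$

For $x\ne x_0$ close to $x_0$, the $S_j$ are distinct. Hence $2\pi i\,\mathcal B\Psi_j(S_j-s)$ is the difference of two branches of $\hat M$. These branches are reached from $s_0$ by paths of bounded length, which can be chosen to avoid any given finite set. By Theorem A, $\Psi_j$ is resurgent, with singularities in $S_j(x)-\Pi(x_0,x)$.

Resurgent series form an algebra that is closed under substitution into convergent power series, and so under inversion of units [KS]. Subdividing a path shows that $\Psi_j$ is resurgent for every path. This includes the constant path, written as a short path followed by its reverse.

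The series in Theorem B is the sum of the entries in the $j$th column of $\Psi_j$, divided by the same sum for the constant path. It is therefore resurgent. ∎

## 5. Growth of resurgent functions at the integers

A sequence converges *in density* if it converges after deletion of a set of indices of density zero. For bounded sequences, this is equivalent to the Cesàro means of the distance to the limit tending to zero.

**Proposition 5.** *Let $f$ be holomorphic and of exponential type in a right half-plane. Let $\hat f$ be endlessly continuable with singularities in $\Pi$, and suppose that*
$$(\Pi-\Pi)\cap2\pi i\mathbb Q\subset(2\pi i/q)\mathbb Z .$$
*Then, on each residue class modulo $q$, either $|f(n)|^{1/n}\to0$, or $|f(n)|^{1/n}\to e^{\operatorname{Re}\omega}$ in density for some $\omega\in\Pi$.*

We first treat one singular point, in the spirit of Pólya [P]. No bound on the singularity is needed.

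**Lemma 6.** *Let $\phi$ be holomorphic near $\{0<|\sigma|\le\epsilon,\ |\arg\sigma|\le2\pi\}$ on the Riemann surface of the logarithm. Suppose that $\phi$ does not extend holomorphically to $0$. Put*
$$g(\lambda)=\frac1{2\pi i}\int_{|\sigma|=\epsilon,\ |\arg\sigma|\le\pi}\phi(\sigma)e^{\lambda\sigma}d\sigma .$$
*Then, along a set of integers $m$ of density one, $|g(m)|^{1/m}\to1$ and $g(m+l)/g(m)\to1$ for each fixed $l$.*

*Proof.* Contracting the contour towards $[-\epsilon,0]$ gives $|g|\le e^{o(|\lambda|)}$ for $\operatorname{Re}\lambda\ge0$. Put
$$\psi(t)=-t^{-1}\log\max_{[t,2t]}|g|,$$
so that $\psi(t)\ge-o(1)$.

We have $\liminf\psi=0$. Otherwise $\int_0^\infty ge^{-\lambda s}d\lambda$ would be holomorphic in a half-plane containing $0$. For $s>\epsilon$ this integral equals $\frac1{2\pi i}\int\phi(\sigma)(s-\sigma)^{-1}d\sigma$. Its continuation across the arc is $\phi(s)$ plus a function holomorphic at $0$. So $\phi$ would be holomorphic at $0$.

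**Step 1: $\psi$ tends to zero along a geometric progression.** For $|\arg\lambda|<\pi$, define $\tilde g(\lambda)$ by the same integral over the rotated arc $|\arg\sigma+\arg\lambda|\le\pi$. Then $\tilde g=g$ on the positive axis, and $|\tilde g|\le e^{o(|\lambda|)}$. Only the endpoints of the arc contribute to $\bar\partial\tilde g$, so $\bar\partial\tilde g=O(e^{-\epsilon|\lambda|})$.

In the plane slit along the negative axis, the harmonic measure of $[L,2L]$ seen from $[1,2]$ is at least $cL^{-1/2}$, as the square-root map shows. Fix a large $L$, and then a slit annulus $W$ in which this harmonic measure is at least $2/L$.

On $tW$, subtract from $\tilde g$ the Cauchy transform of its $\bar\partial$-derivative. For large $t$ this gives a holomorphic function within $e^{-\epsilon t/2}$ of $\tilde g$. The two-constants theorem for this function gives
$$\psi(t)\ge\min\big(2\psi(Lt),\ \epsilon/L\big)-o(1).$$
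Choose a large $t_0$ with $\psi(t_0)<\epsilon/(2L)$. By induction, $\psi(Lt)\le\psi(t)/2+o(1)$ along $t=L^\nu t_0$. So $\psi(t)\to0$ along this progression, to which we now restrict $t$.

**Step 2: passage to the integers.** The subharmonic functions $t^{-1}\log|g(t\lambda)|$ have upper limit at most $0$ in $\operatorname{Re}\lambda>0$, and their maxima on $[1,2]$ tend to $0$. By compactness, Hartogs' lemma and the maximum principle, they tend to $0$ in $L^1_{\rm loc}$.

Fix an open disc $U\supset[1/2,L+1]$ with closure in the half-plane. It follows that $g$ has $p=o(t)$ zeros $\lambda_i$ in $tU$. Write
$$g(\lambda)=e^{\Theta(\lambda)}\prod_i\frac{\lambda-\lambda_i}{t}\quad\text{on }tU.$$
The harmonic functions $t^{-1}\operatorname{Re}\Theta(t\lambda)$ tend to $0$ in $L^1(U)$. Hence $\operatorname{Re}\Theta=o(t)$ and $\Theta'=o(1)$ on $t[1/2,L+1]$.

For $x\in[t,Lt+1]$ outside a set of measure $o(t)$, we have
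$$\sum_i\log\frac{|x-\lambda_i|}t=o(t),\qquad\sum_i\frac1{|x-\lambda_i|^2}=o(1),\qquad\sum_i\frac1{x-\lambda_i}=o(1).$$
The first two estimates follow from Chebyshev's inequality, after discarding points within distance $1$ of a zero. The third follows from the Boole–Loomis inequality [BE, §5.6]: for any $p$ complex numbers $\lambda_i$, the set of real $x$ with $|\sum(x-\lambda_i)^{-1}|>y$ has measure at most $Cp/y$.

At such $x$ we get $\log|g(x)|=o(t)$, and $g(x+y)/g(x)\to1$ uniformly for bounded real $y$. All but $o(t)$ of the integers in $[t,Lt]$ are within distance $1$ of such an $x$. These intervals cover a half-line. ∎

**Proof of Proposition 5.** Fix a residue $r$ and a large $R\notin\mathbb Z$. Put
$$F(s)=\sum_{n>R,\ n\equiv r}f(n)e^{-ns},\qquad e(\lambda)=e^{2\pi i(\lambda-r)/q}.$$
For large real $s$ and large $m_0$, we have the Abel–Plana formula
$$qF(s)=\sum_{|m|<m_0}e^{-2\pi imr/q}\hat f\Big(s-\frac{2\pi im}q\Big)+\sum_\pm\int_R^{R\pm i\infty}\frac{f(\lambda)e^{-\lambda s}e(\lambda)^{\pm m_0}}{1-e(\lambda)^{\pm1}}\,d\lambda .$$
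To obtain it, integrate $fe^{-\lambda s}/(e(\lambda)-1)$ around $[R,\infty)$, expand the finite geometric series, and rotate the rays.

The last two integrals are holomorphic in the strip $|\operatorname{Im}s|<2\pi m_0/q-C$. Since $m_0$ is arbitrary, $F$ is endlessly continuable with singularities in $\Pi+(2\pi i/q)\mathbb Z$.

Now $e^{rs}F(s)$ is a power series in $e^{-qs}$. If its radius of convergence is infinite, the first alternative holds. Otherwise the abscissa of convergence is $\operatorname{Re}\omega$ for some $\omega\in\Pi$. Rescale the power series to $A(w)=\sum a_mw^m$ with radius $1$. We must show that $|a_m|^{1/m}\to1$ in density.

The function $A$ has finitely many singular points $\zeta_1,\dots,\zeta_p$ on the unit circle. By the hypothesis on $\Pi$, no ratio of two distinct ones is a root of unity. By endless continuability, each $A(\zeta_je^{-\sigma})$ satisfies the hypotheses of Lemma 6 for small $\epsilon$. Pushing out Cauchy's contour gives
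$$a_m=\sum_j\zeta_j^{-m}g_j(m)+O(e^{-\epsilon m}).$$
Put $b_j=\zeta_j^{-m}g_j(m)$. By Lemma 6, along a set of density one we have $\max|b_j|=e^{o(m)}$ and, for each fixed $l$,
$$a_{m+l}=\sum_jb_j\zeta_j^{-l}+o(\max|b_j|).\tag{11}$$

Suppose that $|a_m|<e^{-\eta m}$, with $\eta>0$, on a subset of this set that has positive upper density. By Szemerédi's theorem [Sz], applied in blocks of a fixed large length, there is $d\ge1$ such that the subset contains $m,m+d,\dots,m+(p-1)d$ for infinitely many $m$. The numbers $\zeta_j^{-d}$ are distinct, so their Vandermonde matrix is invertible. Then (11) gives $\max|b_j|=O(e^{-\eta m})$, a contradiction. ∎

## 6. Proof of Theorem C

We select $p_n$ among the solutions by its monodromy at infinity. Other solutions may also be single-valued there, so we introduce an auxiliary parameter.

Let $\theta=hz\,d/dz$, and add $\eta h(\theta-1)$ to the operator in (2), where $|\eta|\le1$. The new operator has the form
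$$\sum_{m=0}^kz^{-m}\chi_m(\theta),$$
where the polynomials $\chi_m$ depend holomorphically on $h$ and $\eta$, and $\chi_0=\chi$ at $h=0$.

The existence of $p_n$ gives $\chi_0(1)=0$ for $h=1/n$, and hence for all small $h$. Write $\chi_0(t)=(t-1)\tilde\chi(t)$. By nonresonance, $|\tilde\chi|\ge c>0$ on $[0,1]$ for small $h$. The operator is triangular on monomials. So for $h=1/n$ it has a unique monic polynomial solution $p_n(z,\eta)$ of degree $n$, holomorphic in $\eta$.

**Step 1: the zeros are bounded.** As in [BBS], we use the Riccati equation, but we truncate it at order $n$. Put $y=1/z$ and $\theta p_n/p_n=1+v$, where $v=\sum_{m\ge1}v_my^m$.

Work in $\mathbb C[y]/(y^{n+1})$ with the norm $\sum|a_m|\rho^m$. There $\theta y^m=-(m/n)y^m$, so $\|\theta\|\le1$ and $\|\tilde\chi(1+\theta)^{-1}\|\le1/c$. The equation becomes
$$\tilde\chi(1+v+\theta)\,v=-\sum_{m\ge1}y^m\chi_m(1+v+\theta)\,1 .$$
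Hence $\|v\|\le C(\|v\|^2+\rho)$ whenever $\|v\|\le1$ and $\rho\le1$. By continuity from $\rho=0$, we get $\|v\|\le1$ for some $\rho=\rho_0>0$ independent of $n$ and $\eta$.

The polynomial $y^np_n(1/y,\eta)$ is the Taylor polynomial of degree $n$ of
$$\exp\Big(-n\sum_{m\le n}v_my^m/m\Big).$$
This function has modulus between $e^{-n}$ and $e^n$ on $|y|\le\rho_0$. On $|y|\le\rho_0/10$ the Taylor remainder is at most $e^n10^{-n}<e^{-n}$. So all zeros satisfy $|z|\le10/\rho_0$. Choose $R_1$ such that the zeros and $Z_0$ lie in $|z|<R_1-1$.

**Step 2: expressing $p_n$ through transport matrices.** Take $x_0\in X$ over a point $z_0$ with $|z_0|>R_1$. Let $M_\circ$ be the transport matrix around the circle $|z|=|z_0|$, acting on the Cauchy data $(y,hy',\dots)$ of solutions of the perturbed equation.

Infinity is a regular singular point. So the eigenvalues of $M_\circ$ are $e^{2\pi i\rho_j}$, where the numbers $h\rho_j$ are the roots of $\chi_0$. We have $\rho_1=\lambda$. For $j\ge2$,
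$$\rho_j=\lambda t_j+b_j(h,\eta),\qquad \partial_\eta b_j(0,\eta)=(1-t_j)/\chi'(t_j)\ne0,$$
with $b_j$ holomorphic. Put
$$H(\lambda,\eta)=\prod_{j\ge2}\big(M_\circ-e^{2\pi i\rho_j}\big),\qquad \tau_n(\eta)=\prod_{j\ge2}\big(1-e^{2\pi i\rho_j}\big)\Big|_{\lambda=n}.$$

Divide the $j$th factor of $\tau_n$ by $\max(1,|e^{2\pi int_j}|)$. Every subsequential limit has the form $A-A'e^{2\pi ib_j(0,\eta)}$ with $\max(|A|,|A'|)=1$, and so vanishes to order at most one at $\eta=0$. Consequently, for all large $n$,
$$\max_{l<k}|\tau_n^{(l)}(0)|\ge c>0.\tag{12}$$

Let $Y_n(\eta)$ be the column of Cauchy data of $p_n(\cdot,\eta)$ at $z_0$. When $\tau_n(\eta)\ne0$, the eigenvalue $1$ of $M_\circ$ is simple, with eigenvector $Y_n$. The Cayley–Hamilton theorem then gives a row vector $c_n(\eta)$ with
$$H(n,\eta)=Y_nc_n,\qquad c_nY_n=\tau_n .$$
This vector is the first row of $H$ divided by $p_n(z_0,\eta)\ne0$. So it is holomorphic in $\eta$, and both identities hold for all $\eta$.

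For $x\in X$ over $z$, choose a path from $x_0$ to $x$, with transport matrix $M$. Let $F(x,\lambda,\eta)$ be the first row of $MH$. Then
$$F(x,n,\eta)=p_n(z,\eta)\,c_n(\eta).\tag{13}$$

The parameter $\eta$ enters (1) only through $B$. Tensoring the system with $\mathbb C[\eta]/(\eta^k)$ gives another system of the form (1), with the same $\alpha_i$. So each entry of each of the first $k$ Taylor coefficients of $F$ in $\eta$ is a finite sum of terms
$$e^{\omega\lambda}\varphi(1/\lambda)\times(\text{an entry of a transport matrix from }x_0\text{ to }x),\qquad\omega\in\Gamma.$$
By Theorem A, its Laplace transform is endlessly continuable with singularities in $\Pi(x_0,x)+\Gamma$.

Periods of paths with first label $i$ and last label $j$ lie in a single coset
$$S_j(x)-S_i(x_0)+\omega_{ij}+\Gamma.\tag{14}$$
Here $S_j$ is the primitive of $\alpha_j$ from a fixed base point, which is well defined modulo $\Gamma$, and $\omega_{ij}$ is a constant. For different pairs $(i,j)$, the cosets differ by nonconstant holomorphic functions of $(x_0,x)$. Therefore, for almost every $(x_0,x)$, the set $\Pi(x_0,x)+\Gamma$ satisfies the hypothesis of Proposition 5 with our $q$. Choose $x_0$ so that this holds for almost every $x$.

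**Step 3: convergence.** Fix a residue class $r$ modulo $q$. Call a sequence on this class *negligible* if it is $O(e^{-Ln})$ for every $L$.

By Step 1, the Taylor coefficients in $\eta$ of $Y_n$ and of $p_n(z,\eta)$ are $O(C^n)$. By (12) and $c_nY_n=\tau_n$, the first $k$ Taylor coefficients of $c_n$ are not all negligible. Take the lowest one that is not, and a non-negligible component $c(n)$ of it. By (13), the corresponding component $f$ of the corresponding Taylor coefficient of $F$ satisfies
$$f(x,n)=p_n(z)c(n)+\text{a negligible sequence}.$$

Proposition 5 now shows that, for almost every $x$,
$$|p_n(z)c(n)|^{1/n}\to\phi(z)\ \text{ in density},\qquad \phi(z)\in\{0\}\cup\exp\operatorname{Re}\big(\Pi(x_0,x)+\Gamma\big).$$
The value $0$ occurs only if the sequence is negligible. Choose one such point with $|z^*|>R_1$. Since $|p_n(z^*)|\ge1$, we have $\phi(z^*)>0$. So, for almost every $z$,
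$$|p_n(z)/p_n(z^*)|^{1/n}\to\phi(z)/\phi(z^*)\quad\text{in density}.$$

The left side is at most $|z|+R_1$. Integrate the absolute difference of the two sides against $e^{-|z|}dA$. By dominated convergence, the Cesàro means of these integrals tend to zero. Hence the integrals tend to zero outside a set $\mathcal E_r$ of density zero.

Let $\mu$ be any weak limit point of the root-counting measures along the rest of the class. Along the relevant subsequence, $n^{-1}\log|p_n|$ converges to the potential $u$ of $\mu$, both in $L^1_{\rm loc}$ and at $z^*$. Thus
$$u(z)-u(z^*)=\log\phi(z)-\log\phi(z^*)\quad\text{almost everywhere}.\tag{15}$$
This determines $\mu=\Delta u/2\pi$. So the measures converge to a limit $\mu_r$. Put $\mathcal E=\bigcup_r\mathcal E_r$.

**Step 4: local structure.** Let $z_1\notin Z_0$. Apply (10) with base point over $z_1$. On a disc about $z_1$ we get
$$p_n(z)=A_n\Big(\sum_jb_{j,n}\,a_{j,n}(z)e^{nS_j(z)}+O(e^{-bn/2})\Big).$$
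Here $\max_j|b_{j,n}|=1$, $|A_n|\le C^n$, $|S_j|<b/8$, and the $a_{j,n}$ converge uniformly to zero-free functions.

Every subsequence of the degrees in (a) has a further subsequence on which $n^{-1}\log|A_nb_{j,n}|\to c_j$ for all $j$. Not all $c_j$ are $-\infty$, since $u_r\not\equiv-\infty$. On the open set of full measure where one function $\operatorname{Re}S_j+c_j$ is strictly largest, its term dominates the other terms and the error, locally uniformly. Hence $u_r=\max_j(\operatorname{Re}S_j+c_j)$, which proves (b).

Suppose also that $z_1\notin\operatorname{supp}\mu_r$. By the maximum principle, any $\operatorname{Re}S_j+c_j$ that equals $u_r$ at $z_1$ equals it near $z_1$. So exactly one term is largest at $z_1$, and $p_n$ is eventually zero-free in a fixed neighbourhood of $z_1$ along our subsequence. Since the initial subsequence was arbitrary, zeros do not accumulate at $z_1$. This completes (a).

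**Step 5: periods.** Limits in density are unique, so $u_r$ does not depend on $x_0$. By (15), for almost every triple $(x_0,x,x')$ with $|z_0|>R_1$,
$$u_r(z)-u_r(z')=\operatorname{Re}(\omega-\omega'),\qquad\omega\in\Pi(x_0,x)+\Gamma,\quad\omega'\in\Pi(x_0,x')+\Gamma .$$
Let $i,i'$ be the first labels of the two paths. If $i\ne i'$, then for fixed $x,x'$, formula (14) confines $x_0$ to countably many level curves of $\operatorname{Re}(S_i-S_{i'})$. So $i=i'$ for almost every triple. The two paths then join at $x_0$ to form an admissible path from $x'$ to $x$. This proves (c). ∎

## 7. Sharpness

Both examples use the sensitivity to nearly integral parameters found for Jacobi polynomials in [KM]. We need one observation. If $|p_n(z_1)|\ge e^{-Cn}$ along a subsequence whose root-counting measures converge, then upper semicontinuity gives $u(z_1)\ge-C$ for the limit potential. The limit measure then has no atom at $z_1$.

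**Residue classes are necessary.** Let $p_n$ be the monic multiple of $P_n^{(-n/2,\,0)}$. For even $n$ it has a zero of order $n/2$ at $1$. For odd $n$,
$$|p_n(1)|=2^n\,|(1-n/2)_n|\big/(1+n/2)_n\ge e^{-Cn}.$$
So the even and odd degrees have different limits.

**The exceptional set is necessary, and Conjecture 1 of [BBS] is false.** For $0<b<1$ consider the pencil
$$z^3\frac{d^3}{dz^3}-\Lambda z\frac{d^2}{dz^2}+b\Lambda^2\frac d{dz}-\Lambda^3 .$$
Its characteristic roots are the cube roots of unity, so it is of general type in the sense of [BBS]. Take the eigenvalues $\Lambda_n=(n(n-1)(n-2))^{1/3}=n-1+o(1)$. The coefficients of $p_n=\sum c_mz^m$ satisfy
$$c_m=\frac{\Lambda_n(m+1)(b\Lambda_n-m)}{\Lambda_n^3-m(m-1)(m-2)}\,c_{m+1},\qquad0\le m<n.\tag{16}$$

If $b\Lambda_n$ is an integer, then $p_n$ has a zero of order $b\Lambda_n+1$ at the origin. Let $O_n$ be the set of $b\in(0,1)$ for which $p_n$ has more than $b\Lambda_n$ zeros in $|z|<1/n$. This set is open and contains every multiple of $1/\Lambda_n$ in $(0,1)$. By Baire's theorem, some irrational $b$ lies in infinitely many $O_n$. For this $b$, some subsequential limit has an atom of mass at least $b$ at $0$.

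On the other hand, $b\Lambda_n$ is equidistributed modulo $1$ on every residue class. For the half of the degrees with $\operatorname{dist}(b\Lambda_n,\mathbb Z)\ge1/4$, formula (16) gives
$$|p_n(0)|\ge n!\,\Lambda_n^{-2n}\prod_{m<n}|b\Lambda_n-m|\ge e^{-Cn}.$$
So none of the measures $\mu_r$ has an atom at $0$. The set $\mathcal E$ must therefore be infinite. The root-counting measures do not converge, and hence their Cauchy transforms do not converge almost everywhere.
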